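# Exponential growth in the Novikov complex for almost every analytic metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Novikov's exponential growth conjecture, in the stronger form due to Arnold, for almost every real analytic metric. For any analytic Morse closed 1-form on a closed manifold, the number of gradient trajectories of energy at most $T$ between zeros of adjacent indices is almost surely at most $e^{CT}$. The same bound holds for closed trajectories. Hence the Novikov differential and the zeta function are almost surely convergent series.

## § 1. Introduction

Let $\omega$ be a Morse closed 1-form on a closed manifold $X$. The Novikov complex [N1] is generated by the zeros of $\omega$, and its differential counts gradient trajectories between zeros of adjacent indices. There may be infinitely many such trajectories, so the incidence coefficients are formal series. Novikov conjectured that, for analytic or generic data, their coefficients grow at most exponentially [N2]. Arnold [A] stated a stronger conjecture: generically, the same bound holds for the number of trajectories counted without signs. See [P2] for both versions.

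The conjecture asks whether a number may be substituted for the formal variable. Algebraic models of the Novikov complex allow this. For example, Farber's deformation complex [F1] is polynomial in its parameter, and its values compute cohomology with coefficients in flat bundles.

For the geometric complex, Pajitnov proved that the incidence coefficients are rational functions for a $C^0$-open and $C^0$-dense set of gradients [P1, P2]. He obtained Arnold's bound on a $C^0$-dense set [P2], and showed that the radius of convergence can be arbitrarily small [P3]. Burghelea and Haller [BH] deduced convergence from a volume growth condition, which they also established on a $C^0$-dense set. These results rest on modifications which are small only in the $C^0$ norm, and they do not describe a metric chosen at random.

The main theorem of this paper establishes Arnold's bound for almost every analytic metric. There is no restriction on the dimension, the fundamental group or the cohomology class. "Almost every" has the sense of prevalence [HSY]: we add to an arbitrary analytic metric a small analytic perturbation with independent random Taylor coefficients. The theorem also bounds the number of closed trajectories. The corresponding estimate of Kaloshin and Hunt [KH], for points of period $k$ of prevalent diffeomorphisms, is $\exp(Ck^{1+\delta})$.

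The difficulty is that energy does not control time, since a trajectory can stay near a zero for arbitrarily long. Homoclinic cycles already govern the Lusternik–Schnirelman theory of closed 1-forms, as Farber showed in [F2], correcting [F1]. Here we must control trajectories which are nearly homoclinic. We prove that, almost surely, the durations $\ell_i$ of the visits to the zeros satisfy $\prod(1+\ell_i)\le e^{CT}$.

Our main tool is then a way of counting trajectories by the Monge–Ampère mass of a plurisubharmonic function. In this count a visit of duration $\ell$ costs only a power of $\ell$, although the derivative of the flow is exponential in $\ell$.

The probabilistic part uses interpolation along an orbit and discretization of initial conditions, following Kaloshin and Hunt [KH]. Quantitative Kupka–Smale theorems go back to Yomdin [Y]. Analyticity is essential to our count. We make no assertion about merely smooth metrics, or about genericity in the sense of Baire.

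## § 2. Diophantine gradients

**2.1. Notation.** Let $X$ be a closed real analytic manifold of dimension $n\ge2$, analytically embedded in a cube $(-1,1)^M$. Let $\omega$ be an analytic Morse closed 1-form on $X$.

We describe a metric by its dual $G$, a positive definite section of $S^2TX$. The gradient is $v=-G\omega$, and $\varphi^t$ is its flow. At a zero $p$ the linear part of $v$ is diagonalizable, with nonzero real eigenvalues. The unstable manifold has dimension $\operatorname{ind}p$.

The *energy* of a trajectory segment $\gamma$ is
$$E(\gamma)=-\int_\gamma\omega=\int G(\omega,\omega)\,dt .$$
An *instanton* is a trajectory from a zero $p$ to a zero $q$ with $\operatorname{ind}q=\operatorname{ind}p-1$. The letters $C$ and $c$ denote positive constants which may change from line to line.

**2.2. Random metrics.** Let $e_1,\dots,e_M$ be the orthogonal projections to $TX$ of the coordinate vector fields. Fix $0<r<1$. For $\nu=(\alpha,i,j)$, where $\alpha$ is a multi-index and $i\le j$, put
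$$S_\nu=r^{|\alpha|+1}x^\alpha\,(e_i\otimes e_j+e_j\otimes e_i),\qquad \deg\nu=|\alpha| .$$
Given any analytic section $G_0$ of $S^2TX$, set
$$G_a=G_0+\sum_\nu a_\nu S_\nu ,\tag{2-1}$$
where the $a_\nu$ are independent and uniformly distributed in $[-1,1]$.

The tensors $G_a$ extend holomorphically, with uniform bounds, to a fixed complex neighborhood of $X$. If $G_0$ is positive definite and $r$ is small, all of them are positive definite.

**2.3. Auxiliary data.** Near each zero $p$ choose analytic coordinates $(u,z)$ which diagonalize the linear part of $v$, with $u$ unstable and $z$ stable. Take small disjoint boxes $U_p=\{|u|\le\rho,\ |z|\le\rho\}$.

The local stable manifold in $U_p$ is a graph $u=\psi(z)$. Put
$$h_p=u-\psi(z):U_p\to\mathbf R^{\operatorname{ind}p}.$$
The local unstable manifold is a graph over the $u$-disc. Let $\Sigma_p$ be its boundary, parametrized by the sphere $|u|=\rho$. Both $h_p$ and $\Sigma_p$ are analytic if $G$ is.

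Choose also finitely many small analytic $(n-1)$-discs $D$ transverse to $v$, each identified with the unit disc. We require that every trajectory not contained in a box meet one of the concentric discs $\frac12D$. This applies to every closed trajectory, since $\omega$ is exact on the boxes.

Finally, fix a small $s_0>0$, such that trajectories starting on a disc $D$ or a sphere $\Sigma_p$ stay in one flow box for time $3s_0$.

**2.4. Test segments.** A segment $\varphi^{[0,\tau]}(x)$, $\tau>0$, is a *test segment* in the following two cases. In each case we define a germ $F$ at $x$, and a set $Z$ of degenerate values of the jet $j^1F=(F(x),dF(x))$.

*Type I.* Here $x\in\Sigma_p$, the time $\tau$ is an integer, and $\varphi^\tau(x)\in\frac12U_q$, where $p$ and $q$ have positive index. Put $F=h_q\circ\varphi^\tau|_{\Sigma_p}$. The set $Z$ consists of the jets for which $F(x)=0$ and $dF(x)$ is not onto.

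*Type II.* Here $x$ and $\varphi^\tau(x)$ lie in the same disc $\frac12D$. Put $F=R-\mathrm{id}$, where $R$ is the holonomy from $D$ to $D$ along the segment. The set $Z$ is given by
$$F(x)=0,\qquad \det(dR\otimes dR-I)=0.$$
The second equation holds whenever $dR$ has an eigenvalue of modulus one.

Jets are computed in a fixed finite atlas. In both cases $Z$ is a real algebraic set of codimension at least $d+1$, where $d$ is the dimension of the domain of $F$.

Let $k,t$ be positive integers. A test segment has *size* $(k,t)$ if its energy is at most $k$, if $\tau\le t$, and if, in type II,
$$\operatorname{dist}(\varphi^s x,x)\ge e^{-t}\qquad\text{for } s_0\le s\le\tau-s_0 .\tag{2-2}$$

**2.5. Definition.** *An analytic gradient is Diophantine if it is analytically linearizable near each zero and if, for some auxiliary data and some constant $A$, every test segment of any size $(k,t)$ satisfies*
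$$\operatorname{dist}(j^1F,Z)\ge e^{-Akt}.\tag{2-3}$$

## § 3. The main result

**3.1. Main Theorem.** *Let $X$, $\omega$, $G_0$ and $r$ be as above. For almost every $a$ such that $G_a$ is positive definite, the gradient $v=-G_a\omega$ has the following properties.*

*(a) The stable and unstable manifolds of the zeros intersect transversally, and all closed trajectories are hyperbolic.*

*(b) There is $C=C(a)$ such that, for all $T\ge2$,*
$$\#\{\text{instantons }\gamma:\ E(\gamma)\le T\}\le e^{CT},\tag{3-1}$$
$$\#\{\text{closed trajectories }\gamma:\ E(\gamma)\le T\}\le e^{CT}.\tag{3-2}$$

This is the combination of a probabilistic statement and a deterministic one.

**3.2. Theorem.** *For almost every $a$ such that $G_a$ is positive definite, the gradient is Diophantine.*

**3.3. Theorem.** *Every Diophantine gradient has properties (a) and (b).*

Theorem 3.2 is proved in § 4, and Theorem 3.3 in §§ 5–7.

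**3.4. Application: convergence of the Novikov complex.** Up to normalization, an incidence coefficient is a series $\sum\pm w^{E(\gamma)}$ over the instantons from $p$ to $q$. The logarithm of the zeta function is a similar series over closed trajectories, with each term divided by the multiplicity of the trajectory.

**Corollary.** *For almost every metric (2-1), these series converge absolutely for small $w>0$. If $\xi=[\omega]$ is integral, the Novikov complex is defined over the ring of convergent Laurent series. For all sufficiently small complex $w\ne0$, the Betti numbers of its value at $w$ are the Novikov numbers $b_i(\xi)$.*

Convergence follows from (3-1) and (3-2). For the last assertion, the rank of a matrix of convergent Laurent series over $\mathbf C((w))$ equals the rank of its value at every sufficiently small $w\neq0$.

**3.5. Application: finite-parameter families.** Let $G(s)$ be a smooth family of analytic metrics with finitely many parameters. For almost every $a$, the family $G(s)+\sum a_\nu S_\nu$ satisfies (a) and (b) for Lebesgue almost every $s$ at which it is positive definite.

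This follows from Fubini's theorem, because (a) and (b) define a Borel set of metrics. Indeed, (a) is a countable intersection of open conditions. On that set the numbers of instantons and of closed trajectories of energy less than $T$ are lower semicontinuous.

## § 4. Proof of Theorem 3.2

**4.1. Linearization.** Siegel's theorem [S] states that an analytic vector field with diagonalizable linear part is analytically linearizable if its eigenvalues satisfy
$$\Big|\sum_j m_j\lambda_j-\lambda_i\Big|\ge c|m|^{-C}\qquad\text{for all } i \text{ and all } m\in\mathbf Z_{\ge0}^n,\ |m|\ge2 .$$
Almost every $\lambda\in\mathbf R^n$ satisfies such a condition.

At a zero $p$, the tensors $S_\nu(p)$ of degree zero span $S^2T_pX$. Hence $G_a(p)$ has an absolutely continuous distribution, and the spectrum of the linear part is almost surely simple. Where the spectrum is simple, the map from $G(p)$ to the eigenvalues is a submersion. To see this, diagonalize $G(p)$ and the Hessian simultaneously and vary the diagonal of $G(p)$. Thus $v$ is almost surely linearizable at every zero.

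**4.2. Uniformity.** By a countable covering, it suffices to prove (2-3) for almost all $a$ with $G_a\in\mathcal U$, where $\mathcal U$ is a small ball in the $C^5$ norm. We use the same boxes and discs for all metrics in the doubled ball. The objects $\Sigma_p$ and $h_p$ depend only on $G|_{U_p}$. By the stable manifold theorem with parameters, they are $C^3$ jointly in $G$ and the point, with bounded derivatives.

In type II write $R=\pi_G\circ\varphi^{\tau_1}$. Here $\tau_1$ is $\tau$ rounded to a fixed fine grid, and $\pi_G$ is the local projection to $D$ along the flow. Then the germs $F$ of all test segments with $\tau\le t$ belong to a list of at most $Ct$ functions of $(G,x)$.

By Gronwall's inequality, each of these functions is defined within distance $e^{-Ct}$ of the pair $(G,x)$ giving the segment. Its derivatives of order at most three are bounded there by $e^{Ct}$. All constants in this section are independent of $a$.

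**4.3. Lemma.** *There is $C$ with the following property. Let $G_a\in\mathcal U$, and consider a test segment of size $(k,t)$ with $|F(x)|\le e^{-Ct}$. Then every jet of norm at most one is the derivative of $j^1F$ with respect to the metric in some direction $\sum c_\nu S_\nu$, where*
$$\deg\nu\le Ckt,\qquad \sum|c_\nu|\le e^{Ckt}.$$

*Proof. Step 1: separation.* In both types,
$$\operatorname{dist}(\varphi^sx,x)\ge e^{-Ct}\qquad\text{for } s_0\le s\le\tau-s_0 .\tag{4-1}$$
In type II this is (2-2). In type I the point $\varphi^{-s}x$ lies on the local unstable manifold, at distance at least $c$ from $\Sigma_p$. Therefore
$$\operatorname{dist}(\varphi^sx,x)\ge e^{-Cs}\operatorname{dist}(x,\varphi^{-s}x)\ge ce^{-Cs}.$$

Take an analytic flow box $Q$ of small fixed size, centered at $x_*=\varphi^{s_0}x$, with coordinates $(s,y)$ in which $v=\partial_s$. In type I it is disjoint from all the boxes $U_p$, and in type II it is disjoint from $D$.

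The segment crosses $Q$ first along $y=0$, and later along strands $y=y_1,\dots,y_m$. Each crossing has energy at least $c$, so $m\le Ck$. Flowing backwards for time $s_0$ and using (4-1), we get $|y_i|\ge e^{-Ct}$.

*Step 2: a local perturbation.* Let $\chi\ge0$ be a smooth cutoff with uniformly bounded derivatives, supported in $Q$ close to $x_*$. Let it equal one on a ball of small fixed radius $r_1$ about $x_*$. For $\mu\ge1$ and an affine map $b:\mathbf R^{n-1}\to\mathbf R^{n-1}$, perturb $v$ in the direction
$$\chi\,e^{-\mu|\cdot-x_*|^2}P(y)\,\partial_y,\qquad P(y)=b(y)\prod_{i=1}^m\frac{|y-y_i|^2}{|y_i|^2}.\tag{4-2}$$
The distance in the exponent is that of $\mathbf R^M$.

To first order, a trajectory crossing $Q$ at $y$ is displaced by $\eta(y)=J(y)P(y)$, where
$$J(y)=\int\chi\, e^{-\mu|\cdot-x_*|^2}ds,\qquad J(0)\ge c\mu^{-1/2},\qquad |dJ|\le C\mu .$$
The 1-jet of $\eta$ vanishes at each $y_i$. At $0$ it can be given any value of norm at most one, with $|b|\le\mu^Ce^{Ct}$.

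Only the first crossing therefore affects $j^1F$. The variation of $F$ has the same 1-jet at $x$ as
$$x'\longmapsto L(x')\,\eta\big(y(\varphi^{s_0}x')\big),$$
where $L(x')$ transports a displacement in the $y$-direction to the target of $F$. The map $x'\mapsto y(\varphi^{s_0}x')$ is an immersion with uniform bounds, and $\|L\|_{C^1}\le e^{Ct}$.

Moreover, $L(x)$ has a right inverse of norm at most $e^{Ct}$. In type II it is the derivative of a holonomy. In type I it is the restriction of $d(h_q\circ\varphi^{\tau-s_0})$ to the $y$-directions. The full differential has such a right inverse. Its value on $v$ is $O(|F(x)|)$, because $v$ is tangent to $h_q^{-1}(0)$. By our hypothesis on $|F(x)|$, the direction $v$ can be omitted.

Thus every jet of norm at most one is produced by (4-2), with $|b|\le\mu^Ce^{Ct}$.

For a vector field $W$ on $Q$, the symmetric tensor
$$K(W)=-\frac{W\otimes v+v\otimes W}{\omega(v)}+\frac{\omega(W)}{\omega(v)^2}\,v\otimes v$$
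satisfies $-K(W)\omega=W$. So (4-2) comes from the variation of the metric
$$K_0=\chi\,e^{-\mu|\cdot-x_*|^2}\sum f_{ij}\,e_i\otimes e_j ,$$
where $f=(f_{ij})$ is the matrix of $K(P\partial_y)$ in $\mathbf R^M$.

Using the analytic retraction of a tubular neighborhood onto $X$, extend $f$ holomorphically to a ball of fixed radius $r_2$ about $x_*$ in $\mathbf C^M$. Its supremum there satisfies $\|f\|\le\mu^Ce^{Ckt}$. We may assume that $\chi$ is supported within distance $r_2/10$ of $x_*$.

*Step 3: an analytic perturbation.* Let $f^N$ be the Taylor polynomial of $f$ of degree $N$ at $x_*$, and put
$$K_1=e^{-\mu|\cdot-x_*|^2}\sum f^N_{ij}\,e_i\otimes e_j .$$
On the ball of radius $r_1$, Cauchy's estimates give $\|f^N-f\|_{C^5}\le Ce^{-N}\|f\|$. On any fixed bounded subset of $\mathbf C^M$ they give $|f^N|\le C^N\|f\|$. At real points outside the ball of radius $r_1$, the Gaussian factor is at most $e^{-\mu r_1^2}$. Taking $\mu=C_1N$ with $C_1$ large, we obtain
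$$\|K_1-K_0\|_{C^5}\le CN^Ce^{Ckt-N}.$$
Choose $N=C_2kt$, with $C_2$ so large that the variations of $j^1F$ caused by $K_0$ and $K_1$ differ by at most $1/4$.

The coefficients of $K_1$ are entire functions, bounded by $e^{Ckt}$ on the polydisc of radius $2/r$. Hence $K_1=\sum c_\nu S_\nu$ with $|c_\nu|\le e^{Ckt}2^{-\deg\nu}$. For large $C_3$, discarding the terms of degree greater than $C_3kt$ changes the variation of $j^1F$ by at most $1/4$.

We have realized every jet of norm at most one up to an error of $1/2$. Repeating the construction on the error and summing a geometric series proves the lemma. ∎

**4.4. End of the proof.** Fix $k,t$ and a large $A$, and put $\varepsilon=e^{-Akt}$. We bound the outer measure of the set of $a$ with $G_a\in\mathcal U$ for which some test segment of size $(k,t)$ violates (2-3). The constants below do not depend on $A$.

Let $m$ be the dimension of the jet space. Lemma 4.3 applies to a violating segment. By the Cauchy–Binet formula, there are $m$ coordinates $a_\nu$ of degree at most $Ckt$ with respect to which the Jacobian of $j^1F$ has absolute value at least $\delta=e^{-Ckt}$. There are at most $e^{Ckt}$ choices of these coordinates and of the function $F$. Fix one choice.

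Replace $x$ by the nearest point of a fixed $\varepsilon$-net with at most $C\varepsilon^{-d}$ points. The Jacobian remains at least $\delta/2$. The jet now belongs to the set $Z'$ of jets which have norm at most $e^{Ct}$ and lie within $e^{Ct}\varepsilon$ of $Z$.

Inside a ball of radius $L\ge1$, the $\eta$-neighborhood of a fixed real algebraic set of codimension at least $d+1$ has volume at most $CL^C\eta^{d+1}$ for $\eta\le1$; see [W]. Thus
$$\operatorname{vol}Z'\le e^{Ct}\varepsilon^{d+1}.$$

Freeze the net point and all the other coordinates of $a$. Divide the remaining cube $[-1,1]^m$ into cubes of side at most $e^{-Ckt}$, with $C$ large. By 4.2, on each small cube containing a parameter under consideration, $j^1F$ is defined and injective, with Jacobian at least $\delta/4$. So these parameters have measure at most $e^{Ckt}\varepsilon^{d+1}$.

Integrate over the frozen coordinates, and sum over the net and over the choices. The result is at most $e^{(C-A)kt}$. Since
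$$\sum_{k,t\ge1}e^{(C-A)kt}\longrightarrow0\qquad\text{as }A\to\infty,$$
almost every $a$ satisfies (2-3) for some $A$. ∎

## § 5. The time spent near the zeros

From now on $v$ is a fixed Diophantine gradient, and constants may depend on it. Condition (2-3) for segments of type I gives the transversality in 3.1(a) at once.

**5.1. Passages.** Around each zero choose linearizing coordinates $\kappa_p=(u,z)$, in which
$$\varphi^t(u,z)=(e^{t\Lambda}u,\ e^{-t\Lambda'}z)\tag{5-1}$$
with $\Lambda,\Lambda'$ positive diagonal matrices. Scale them so that the box $B_p=\{|u|\le1,\ |z|\le1\}$ is very small. In particular, $2B_p$ lies in the chart and in $\frac14U_p$, and misses the discs $D$.

A *passage* of a trajectory is a maximal time interval spent in one box $B_p$. Its *index* is $\operatorname{ind}p$, and its duration may be infinite. Closed trajectories are traversed periodically.

Between two passages a trajectory crosses $2B_p\setminus B_p$, which takes energy at least $c$. Outside the boxes, $G(\omega,\omega)\ge c$. Therefore a segment of energy $E$ has at most $C(1+E)$ passages and spends time at most $CE$ outside them.

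Call two distinct passages of one trajectory a *rising pair* if the index of the later one is at least the index of the earlier one.

**5.2. Lemma.** *Let a rising pair have durations $\ell,\ell'$, and let the segment between its passages have energy $E$ and duration $t$. Then*
$$\min(\ell,\ell')\le C(1+E)(1+t).$$

*Proof.* Let the passages be at $p$ and $q$. Suppose both last at least $L$, where $L\ge C_1(1+t)$ and $C_1$ is large. Parametrize the trajectory $\gamma$ so that the first passage ends at time $0$. Since $\gamma$ leaves $B_p$, we have $\operatorname{ind}p\ge1$.

By (5-1), $\gamma(0)$ lies within $Ce^{-cL}$ of a point of the local unstable manifold on $\partial B_p$. That point reaches some $x\in\Sigma_p$ at a time $t_0\le C$.

Choose an integer $\tau\ge1$ with $t\le t_0+\tau\le t+C$. The point $\gamma(t_0+\tau)$ stays in $B_q$ for a further time at least $L-C$. So it lies within $Ce^{-cL}$ of the local stable manifold of $q$.

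By Gronwall's inequality, $\varphi^{[0,\tau]}(x)$ follows $\gamma$ within distance $e^{-cL/2}$. It is thus a test segment of type I, of energy at most $E+C$, with $|F(x)|\le Ce^{-cL/2}$.

Since $\dim\Sigma_p<\operatorname{ind}q$, the differential $dF$ is not onto. Hence $\operatorname{dist}(j^1F,Z)=|F(x)|$, and (2-3) gives $L\le C(1+E)(1+t)$. ∎

We now eliminate the time from this estimate. Let $\lambda(E)$ be the supremum of $1$ and of the numbers $\min(\ell,\ell')$ over all rising pairs separated by energy at most $E$.

**5.3. Lemma.** $\ \log\lambda(E)\le C\log^2(2+E)$.

*Proof.* For small $E$ there are no such pairs, so $\lambda(E)=1$. It suffices to prove
$$\lambda(E)\le\theta^{2n+3}\lambda(E/2),\qquad \theta=C(1+E)^2,\tag{5-2}$$
assuming that $\lambda(E/2)$ is finite. The lemma then follows by iteration.

Put $\lambda_m=\theta^m\lambda(E/2)$. Suppose that both passages of a rising pair, separated by energy at most $E$, are longer than $\lambda_{2n+3}$. Consider these two passages and all passages between them.

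Among any three of them with the same index, two are separated by energy at most $E/2$. Hence at most $2(n+1)$ of them are longer than $\lambda_0$. So for some $m\le 2n+2$ no duration belongs to the interval $(\lambda_m,\lambda_{m+1}]$.

List in order of time the passages longer than $\lambda_m$. The list begins and ends with our rising pair, so the index cannot decrease at every step. Some two consecutive members therefore form a rising pair.

All passages between these two last at most $\lambda_m$. The segment between them thus lasts at most $C(1+E)\lambda_m$. By Lemma 5.2, one of the two has duration at most $\theta\lambda_m=\lambda_{m+1}$, provided the constant in $\theta$ is large. This contradicts the choice of $m$. ∎

**5.4. Proposition.** *Let $\gamma$ be an instanton or a closed trajectory of energy at most $T$, where $T\ge2$. Let $\ell_1,\ell_2,\dots$ be the durations of its finite passages, taken over one period in the closed case. Then*
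$$\sum_m\ell_m\le e^{C\log^2T},\qquad\prod_m(1+\ell_m)\le e^{CT}.\tag{5-3}$$

*Proof.* Consider an instanton from $p$ to $q$. Each finite passage has index at least $\operatorname{ind}p$ or at most $\operatorname{ind}q$, so it forms a rising pair with one of the two infinite passages. On a closed trajectory, each passage forms a rising pair with its next repetition. In both cases $\ell_m\le\lambda(T)$. As there are at most $CT$ passages, the first inequality follows.

Order the durations so that $\ell_1\ge\ell_2\ge\cdots$. At least $m/(n+1)$ of the $m$ longest passages have the same index. If $m\ge2(n+1)$, two of these are separated by energy at most $2(n+1)T/m$. Therefore
$$\ell_m\le\lambda\big(2(n+1)T/m\big).$$
For smaller $m$ this holds because $\ell_m\le\lambda(T)$. By Lemma 5.3,
$$\sum_m\log(1+\ell_m)\le C\sum_{m\le CT}\log^2(2+CT/m)\le CT,$$
since $\log^2(2+C/x)$ is integrable at $x=0$. ∎

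**5.5. Corollary.** *An instanton from $p$ to $q$ of energy at most $T$, with $\operatorname{ind}q\ge1$, gives a zero $x\in\Sigma_p$ of $F=h_q\circ\varphi^\tau$. Here $\tau$ is an integer, and*
$$\tau\le e^{C\log^2T},\qquad\log\|dF(x)^{-1}\|\le e^{C\log^2T}.$$

*Proof.* Let $\tau$ be the first positive integer in the final passage, and apply (5-3) and (2-3). ∎

## § 6. Closed trajectories

A closed trajectory may wind several times around a very thin tube, so that (2-2) holds only for very large $t$. The next proposition deals with this possibility.

**6.1. Proposition.** *Let $\gamma$ be a primitive closed trajectory of energy at most $T$, where $T\ge2$, passing through $x\in\frac12D$. Then $\gamma$ is hyperbolic, and its Poincaré map $R$ satisfies*
$$\log\|(dR(x)-I)^{-1}\|\le e^{C\log^2T}.$$

*Proof.* Let $\tau$ be the period and $k=\lceil T\rceil$. By (5-3), $c\le\tau\le e^{C\log^2T}$. For $s\in\mathbf R/\tau\mathbf Z$ put
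$$\Delta(s)=\max_{x'\in\gamma}\operatorname{dist}(\varphi^sx',x').$$
This function is even and subadditive, and
$$\Delta(s)\le C|s|,\qquad\Delta(s)\le e^{C\tau}\operatorname{dist}(\varphi^sx,x).$$
The curve $\gamma$ crosses a flow box of fixed size at $x$ in fewer than $K=Ck$ strands. Call an element of $\mathbf R/\tau\mathbf Z$ a *fraction* if it has order at most $K$. For $\eta\le cK^{-4}$ we have the following two facts.

(i) *If $\Delta(s)\le\eta$, then $s$ lies within $CK\eta$ of a fraction.* Indeed, the points $\varphi^{js}x$, $0\le j\le K$, lie within $K\eta$ of $x$. Two of them are on the same strand. So $js$ is within $CK\eta$ of $0$ for some $1\le j\le K$.

(ii) *Let $\Gamma(\eta)$ be the group generated by the fractions with $\Delta\le\eta$. Then $|\Gamma(\eta)|\le K$, and $\Delta\le K^2\eta$ on $\Gamma(\eta)$.* To see this, adjoin generators one at a time, using only those which enlarge the group. Each step increases the maximum of $\Delta$ by at most $K\eta$. If the old group has order at most $K$, the new one has order at most $K^2$, so its elements are at least $\tau/K^2$ apart. As $\Delta$ is small on them, they give points on different strands. The new order is thus again at most $K$. Since the order at least doubles at each step, there are at most $\log_2K$ steps.

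Let $B$ be a large integer, and put
$$t_m=(Bk)^{m+1}\lceil\tau\rceil,\qquad\eta_m=e^{-t_m}.$$
The groups $\Gamma(\eta_m)$ decrease. So $\Gamma(\eta_m)=\Gamma(\eta_{m+1})$ for some $m\le\log_2K$. Let $b$ be the order of this group. By (ii), the trajectory of $x$ returns to $D$ at a time $\tau'$ within $CK^2\eta_{m+1}$ of $\tau/b$. The holonomy $R_1$ along this segment satisfies
$$|R_1(x)-x|\le CK^2\eta_{m+1}.\tag{6-1}$$

We claim that this segment has size $(k,2t_m)$. Otherwise $\Delta(s)\le e^{C\tau-2t_m}$ for some $s\in[s_0,\tau'-s_0]$. By (i), $s$ then lies within $\eta_m$ of a fraction with $\Delta\le\eta_m$. That fraction is a multiple of $\tau/b$, which is impossible.

For large $B$, (2-3) and (6-1) show that $dR_1(x)$ lies at distance at least $\frac12e^{-2Akt_m}$ from the nonhyperbolic matrices. Comparing it with its scalar multiples, we find that each eigenvalue $\mu$ satisfies $\big||\mu|-1\big|\ge e^{-Ckt_m}$. Cramer's rule now gives
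$$\|(dR_1(x)^b-I)^{-1}\|\le e^{Ckt_m},\tag{6-2}$$
with $C$ independent of $B$.

The iterate $R_1^b$ is defined within distance $e^{-C\tau}$ of $x$, with $C^2$ norm at most $e^{C\tau}$. By (6-1), its derivative at $x$ differs from $dR_1(x)^b$ by at most $e^{C\tau}K^2\eta_{m+1}$. So by (6-2) the map $R_1^b-\mathrm{id}$ is injective on a ball of radius $e^{-Ckt_m}$ about $x$.

For large $B$ this ball contains $R_1(x)$. Both $x$ and $R_1(x)$ are fixed by $R_1^b$, so they coincide. Since $\gamma$ is primitive, $b=1$ and $R_1=R$. Finally, $t_m\le e^{C\log^2T}$, so (6-2) is the required estimate. ∎

This completes the proof of property (a).

## § 7. Proof of Theorem 3.3

Fix a large $R_0$. A *potential of height $H$* on $\mathbf C^d$ is a continuous nonnegative plurisubharmonic function which is at most $H$ on the ball $|x|\le R_0$. For such a function $U$, the Monge–Ampère measure $(dd^cU)^d$ is a positive measure, defined locally and invariant under biholomorphisms. The Chern–Levine–Nirenberg inequality states that
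$$\int_{|x|\le R_0/2}(dd^cU)^d\le CH^d ;\tag{7-1}$$
see [BT].

A *step* is a holomorphic map $g$ into the ball of radius $R_0$ in some $\mathbf C^{d'}$, defined near an ellipsoid
$$\Omega=\{x\in\mathbf C^d:\ |L(x-x_0)|\le1\},\qquad|x_0|\le R_0,$$
where $L$ is an invertible matrix. Its *cost* is
$$h=\log_2(2+8R_0\|L\|).$$
Thus a thin ellipsoid has only a logarithmic cost. We write $\frac14\Omega$ and $\frac18\Omega$ for the concentric smaller ellipsoids. All dimensions below are bounded in terms of $M$.

**7.1. Lemma.** *Let $g$ be a step of cost $h$, and let $U$ be a potential of height $H$ on its target. Then there is a potential of height $hH$ on $\mathbf C^d$ which equals $U\circ g$ on $\frac14\Omega$.*

*Proof.* The function $\beta=\log_2(4|L(x-x_0)|)$ is plurisubharmonic. It is at most $0$ on $\frac14\Omega$, at least $1$ outside $\frac12\Omega$, and at most $h$ on the ball of radius $R_0$. Take $\max(U\circ g,H\beta)$ on $\Omega$, and $H\beta$ outside $\frac12\Omega$. The two definitions agree on the overlap. ∎

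Consider a chain of steps $g_1,\dots,g_m$, with ellipsoids $\Omega_i$ and costs $h_i$, which starts and ends in $\mathbf C^d$, $d\ge1$. Put $F=g_m\circ\dots\circ g_1$. Call a point $x$ *central* if $|x|\le R_0/4$ and $g_{i-1}\circ\dots\circ g_1(x)\in\frac18\Omega_i$ for all $i$.

**7.2. Lemma.** *For $0<\varepsilon\le1$, the number of central zeros of $F$ with $\|dF^{-1}\|\le1/\varepsilon$ is at most*
$$C\Big[\Big(\log\frac1\varepsilon+\sum_i h_i\Big)\prod_i h_i\Big]^d .$$

*Proof.* Put $\rho_0=2^{-C\sum h_i}$. By Cauchy's estimates, the successive images of the complex ball of radius $\rho_0$ about a central point lie in the sets $\frac14\Omega_i$. In particular, $|F|\le R_0$ on that ball.

Put $\rho_1=c\varepsilon\rho_0^2$ and $\delta=\varepsilon\rho_1/4$, and consider one of our zeros. By the inverse function theorem, $F$ is injective on the ball of radius $2\rho_1$ about it, and the image of the ball of radius $\rho_1$ contains $\{|y|<2\delta\}$. The balls of radius $\rho_1$ about different zeros are therefore disjoint.

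Start with the potential $\max(0,\log(|y|/\delta))$, and apply Lemma 7.1 to $g_m,\dots,g_1$ in turn. We obtain a potential $U$ of height $\log(R_0/\delta)\prod h_i$ which equals $\max(0,\log(|F|/\delta))$ on each of these balls.

The Monge–Ampère measure of the starting potential lies on the sphere $|y|=\delta$, and its mass is a positive constant independent of $\delta$. So each ball carries this mass for $(dd^cU)^d$. Now apply (7-1). ∎

**7.3. Counting instantons.** There are only finitely many instantons ending at zeros of index zero, since each zero of index one emits two trajectories. Consider any other instanton of energy at most $T$, and its map $F=h_q\circ\varphi^\tau|_{\Sigma_p}$ from Corollary 5.5.

Write $\varphi^\tau$ as a composition of time-one maps. For each passage, combine the factors which start and end in that passage into a single map. Express this map as a linearizing chart, followed by the linear map (5-1) for an integer time $\tau_i\le\ell_i$, followed by the inverse chart. By 5.1, $F$ becomes a composition of at most $CT$ maps of the following two kinds.

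*Standard maps.* These are local parametrizations of the spheres $\Sigma_p$, the map $\varphi^1$, the charts $\kappa_p^{\pm1}$ and the maps $h_q$. They form a finite list of analytic maps on compact sets. Maps defined on parts of $X$ are extended by the tubular retraction.

Each standard map extends to a bounded holomorphic map on a complex ball of fixed radius $r_0$ about any point of its compact domain. We choose the center from a fixed finite $r_0/8$-net, within $r_0/8$ of the point given by our instanton. This gives finitely many possible steps, all of bounded cost.

*Linear maps.* For the map (5-1) with time $\tau_i$ we use the ellipsoid
$$\Omega=\{(u,z)\in\mathbf C^n:\ |(e^{\tau_i\Lambda}u,\ z)|\le16\}.$$
Its image lies in the ball of radius $16$. The point given by the instanton lies in $\frac18\Omega$, since it and its image belong to the unit box. The cost is at most $C(1+\tau_i)$.

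We have assigned to the instanton a chain of steps for which it is a central zero. By (5-3),
$$\prod(1+\tau_i)\le e^{CT},\qquad\text{and hence}\qquad \sum h_i+\prod h_i\le e^{CT}.\tag{7-2}$$

At most $e^{CT}$ different chains occur. Indeed, the kinds of steps and their centers can be chosen in at most $e^{CT}$ ways. The number of sequences of $j\le CT$ integers $\tau_i\ge0$ satisfying (7-2) is at most
$$e^{2CT}\sum_{\tau_1,\dots,\tau_j}\prod_i(1+\tau_i)^{-2}\le e^{2CT}2^j .$$

By Corollary 5.5, Lemma 7.2 applies with $\log(1/\varepsilon)=e^{C\log^2T}$. Together with (7-2), it shows that each chain accounts for at most $e^{CT}$ instantons. This proves (3-1).

**7.4. Counting closed trajectories.** Let $\gamma$ be a primitive closed trajectory of energy at most $T$ and period $\tau$, passing through $x\in\frac12D$. Let $\kappa$ denote analytic flow box coordinates along $D$. Then $(x,\tau-\lfloor\tau\rfloor)$ is a zero of
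$$F(y,s)=\kappa\big(\varphi^{\lfloor\tau\rfloor}(\varphi^sy)\big)-\kappa(y),\qquad y\in D,\quad 0\le s\le1 .$$
The differential at this zero is block triangular, with diagonal blocks $dR-I$ and $1$, and its norm is at most $e^{C\tau}$. By Proposition 6.1,
$$\log\|dF^{-1}\|\le e^{C\log^2T}.$$

Decompose $\varphi^{\lfloor\tau\rfloor}$ as in 7.3, carrying $y$ along as an additional unchanged coordinate. The first map $(y,s)\mapsto(\varphi^sy,y)$ and the last map $(x',y)\mapsto\kappa(x')-\kappa(y)$ are added to the list of standard maps. For the linear steps use the ellipsoids $|(e^{\tau_i\Lambda}u,z,y)|\le16$.

Estimate (7-2) holds again by (5-3). The argument of 7.3 therefore gives at most $e^{CT}$ primitive closed trajectories. Each has energy at least $c$, so including multiple covers increases the count by a factor of at most $CT$. This proves (3-2), and with it Theorems 3.3 and 3.1. ∎

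## References

[A] V. I. Arnold, *Dynamics of intersections*, in: Analysis, et cetera, Academic Press, 1990, 77–84.

[BT] E. Bedford, B. A. Taylor, *The Dirichlet problem for a complex Monge–Ampère equation*, Invent. Math. 37 (1976), 1–44.

[BH] D. Burghelea, S. Haller, *Dynamics, Laplace transform and spectral geometry*, J. Topol. 1 (2008); arXiv:math/0508216.

[F1] M. Farber, *Topology of closed 1-forms and their critical points*, arXiv preprint, November 1998.

[F2] M. Farber, *Zeros of closed 1-forms, homoclinic orbits, and Lusternik–Schnirelman theory*, arXiv:math/0106046.

[HSY] B. Hunt, T. Sauer, J. Yorke, *Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces*, Bull. Amer. Math. Soc. 27 (1992), 217–238.

[KH] V. Kaloshin, B. Hunt, *Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I*, Ann. of Math. 165 (2007), 89–170.

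[N1] S. P. Novikov, *Multivalued functions and functionals. An analogue of the Morse theory*, Soviet Math. Dokl. 24 (1981), 222–226.

[N2] S. P. Novikov, *Quasiperiodic structures in topology*, in: Topological Methods in Modern Mathematics, Publish or Perish, 1993, 223–233.

[P1] A. Pajitnov, *The incidence coefficients in the Novikov complex are generically rational functions*, arXiv:dg-ga/9603006.

[P2] A. Pajitnov, *Incidence coefficients in the Novikov complex for Morse forms: rationality and exponential growth properties*, arXiv:dg-ga/9604004.

[P3] A. Pajitnov, *On the conical Novikov homology*, arXiv:1912.09725.

[S] C. L. Siegel, *Über die Normalform analytischer Differentialgleichungen in der Nähe einer Gleichgewichtslösung*, Nachr. Akad. Wiss. Göttingen (1952), 21–30.

[W] R. Wongkew, *Volumes of tubular neighbourhoods of real algebraic varieties*, Pacific J. Math. 159 (1993), 177–184.

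[Y] Y. Yomdin, *A quantitative version of the Kupka–Smale theorem*, Ergodic Theory Dynam. Systems 5 (1985), 449–472.
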